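# Closed embedded self-shrinkers from arbitrary isoparametric foliations, and a non-round shrinking sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every isoparametric hypersurface $M\subset S^n$ we construct a closed embedded self-shrinker in $\mathbb R^{n+1}$ diffeomorphic to $S^1\times M$. This removes the assumption of equal multiplicities from a theorem of Riedler. We also show that these hypersurfaces and the round sphere do not exhaust the closed embedded self-shrinkers built from isoparametric leaves: $\mathbb R^{14}$ contains an embedded self-shrinker that is diffeomorphic to $S^{13}$ and is not round.

## 1 Introduction

A family of hypersurfaces in $\mathbb R^{n+1}$ moves by *mean curvature flow* if its velocity is its mean curvature vector $\mathbf H$. Closed hypersurfaces develop singularities under this flow. By Huisken's monotonicity formula [Hu], the singularities are modelled on *self-shrinkers*, which move by dilations. We normalise self-shrinkers by $\mathbf H=-\mathbf x^\perp$, so that the round one has radius $\sqrt n$.

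Fix an isoparametric foliation of $S^n$. We call a hypersurface of $\mathbb R^{n+1}$ *invariant* if it is a union of dilated leaves, the two focal leaves being allowed. Extending work of Angenent [An] and McGrath [Mc], Riedler [Ri] found an invariant embedded self-shrinker $S^1\times M$ whenever the multiplicities $m_1,m_2$ of the principal curvatures of the leaf $M$ agree. We remove this hypothesis.

**Theorem A.** *For every closed connected isoparametric hypersurface $M\subset S^n$, $n\ge2$, there is an invariant closed embedded self-shrinker in $\mathbb R^{n+1}$ diffeomorphic to $S^1\times M$.*

This gives $S^1\times S^k\times S^l\subset\mathbb R^{k+l+2}$ for all $k,l\ge1$, as anticipated in [Mc]. It also covers all the examples of Ferus, Karcher and Münzner [FKM], including the inhomogeneous ones.

In [Ri], equal multiplicities provide a reflection that closes up the profile curve. They are still assumed in the extension to $\lambda$-hypersurfaces by Lai and Wei [LW2]. For minimal hypersurfaces of $S^{n+1}$, unequal multiplicities were treated in [FT, LW1], but that problem has the reflection in an equator. Ours has no reflection. We use a degree argument in the spirit of White [Wh], varying the multiplicities through real values as Cheng, Lai and Wei do in [CLW].

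One would like to complete Theorem A to a classification. For rotational symmetry this is known. By Kleene and Møller [KM] and Perdomo and Wei [PW] (see also Duan [Du] for $n=2$), the only closed embedded examples are the round sphere and Angenent's doughnut. For general foliations the corresponding statement is false.

**Theorem B.** *Consider the foliation of $S^{13}\subset\mathbb R^{14}$ by the adjoint orbits of $G_2$. There is an invariant embedded self-shrinker that is diffeomorphic to $S^{13}$ and is not round. For each focal leaf $V$ there is also an invariant closed embedded self-shrinker diffeomorphic to an $S^3$-bundle over $V$.*

Thus Brendle's theorem [Br], that an embedded self-shrinking sphere in $\mathbb R^3$ is round, does not extend to all dimensions. Immersed shrinking spheres were constructed in [Dr, DK]. To our knowledge no embedded non-round one was known. Our profile curve oscillates about a minimal cone, as in Hsiang's counterexamples to the spherical Bernstein problem [Hs].

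We do not settle whether the shrinker of Theorem A is always unique. The proof gives the following case.

**Proposition C.** *If $k$ and $l$ are both sufficiently large, exactly one closed connected embedded self-shrinker is a union of dilated regular leaves of the foliation of $S^{k+l+1}$ by products $S^k\times S^l$.*

Section 2 recalls the reduction to a geodesic equation and collects its general properties. Section 3 proves Theorem A and Proposition C. Section 4 proves Theorem B by shooting, apart from one quantitative proposition, which is proved in Section 5.

## 2 Reduction and profile equation

### 2.1 Isoparametric foliations

We use the following facts from [Mü]. A regular leaf has $g$ distinct principal curvatures with alternating multiplicities $m_1,m_2\ge1$, and $n-1=\frac g2(m_1+m_2)$. The focal leaves $V_1,V_2$ have codimensions $m_1+1$ and $m_2+1$. The regular leaves are the tubes $M_\varphi$ of radius $\varphi\in(0,\pi/g)$ about $V_1$. The foliation in Theorem B has $g=6$ and $m_1=m_2=2$.

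A curve $(r,\varphi)$ generates the hypersurface $\bigcup rM_\varphi$. By [PT] and [Ri, Section 2], this hypersurface is a self-shrinker if and only if the curve is a geodesic of
$$r^{2n-2}e^{-r^2}\sin^{2m_1}(\tfrac g2\varphi)\cos^{2m_2}(\tfrac g2\varphi)\,(dr^2+r^2d\varphi^2).$$
A simple closed geodesic generates an embedded $S^1\times M$.

### 2.2 Geodesic equation

Put $\theta=\frac g2\varphi$, $\theta^*=\arctan\sqrt{m_1/m_2}$ and
$$x=\tfrac g2\log(r/\sqrt n),\qquad y=\theta-\theta^*.$$
The domain is now a horizontal strip, whose boundary lines we call the *walls*. Up to a constant, the metric is $\rho^2(dx^2+dy^2)$ with $\rho=F(x)G(y)$, $F(0)=G(0)=1$ and
$$a(x):=-\frac{F'}F=\frac{2n}g(e^{4x/g}-1),\qquad b(y):=-\frac{G'}G=m_2\tan\theta-m_1\cot\theta .$$
Both $a$ and $b$ vanish at $0$ and have positive derivative. In Euclidean arclength $s$ the geodesics satisfy
$$\dot x=\cos\alpha,\qquad \dot y=\sin\alpha,\qquad \dot\alpha=a(x)\sin\alpha-b(y)\cos\alpha. \tag{$*$}$$
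For a graph $y(x)$ of slope $\tan\phi$ this reads
$$\frac{d\phi}{dx}=a(x)\tan\phi-b(y). \tag{1}$$
For graphs over the $y$-axis, the roles of $a$ and $b$ are exchanged.

The axes are geodesics: $x=0$ is the round sphere and $y=0$ is the minimal cone. Every other geodesic meets them transversally. At a critical point of $x$ one has $\ddot x=-a(x)$, and similarly for $y$. Hence:

**Lemma 2.1.** *On a geodesic other than an axis, each critical point of $x$ or $y$ is a nondegenerate positive maximum or a nondegenerate negative minimum.*

The equation makes sense for real $m_1,m_2\ge1$ and $g>0$, with $n=1+\frac g2(m_1+m_2)$. A dilation of the strip replaces $(a,b)$ by $(\epsilon a(\epsilon\,\cdot),\epsilon b(\epsilon\,\cdot))$. With $\epsilon=(2m_1+2m_2)^{-1/2}$, the new function $b$ satisfies
$$b'=\frac12\Big(\frac{\cos^2\theta^*}{\cos^2\theta}+\frac{\sin^2\theta^*}{\sin^2\theta}\Big)\ge\frac12,\qquad\theta=\theta^*+\epsilon y.$$
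If $g=2$ and $\min(m_1,m_2)\to\infty$, the dilated pairs converge smoothly on compact sets to the *Gaussian pair* $a=x$, $b=y$ on $\mathbb R^2$.

We call the dilated pairs and the Gaussian pair *admissible*. Convergence of admissible pairs will mean either convergence of the parameters or this convergence to the Gaussian pair.

### 2.3 Elementary properties

In the next two lemmas $(a_j,b_j)\to(a,b)$ are admissible, and a geodesic with index $j$ belongs to the $j$-th pair. The first lemma is a form of the instability argument used in compactness theorems such as [CM].

**Lemma 2.2.** *Suppose two sequences of geodesics converge, on compact parameter intervals, to the same maximal geodesic $\gamma$. Then for large $j$ the two geodesics meet, at parameters that lie in a fixed compact interval and differ by $o(1)$.*

*Proof.* The linearisation of $(*)$ for normal graphs over $\gamma$ is
$$Lu=\rho^{-1}\frac{d}{ds}(\rho\dot u)+(\dot\alpha^2+a'\sin^2\alpha+b'\cos^2\alpha)u .$$
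From $\frac d{ds}(\rho\dot\alpha)=\rho(a'-b')\sin\alpha\cos\alpha$ we get $L\sin\alpha=a'\sin\alpha$ and $L\cos\alpha=b'\cos\alpha$. Let $u$ be one of these two functions that is not identically zero. For compactly supported $\chi$,
$$-\int\rho\,\chi u\,L(\chi u)=\int\rho u^2\dot\chi^2-\int\rho\chi^2\,uLu.$$

We have $\int ds/\rho=\infty$ at both ends of $\gamma$. Indeed $\rho\le1$, and an end of finite length tends to a wall, where $\rho$ is at most a constant times the distance to the wall. So $\chi$ can equal $1$ on any given compact interval while $\int\rho\dot\chi^2$ is arbitrarily small. Therefore $-L$ has a negative Dirichlet eigenvalue on some compact interval.

Write the two geodesics as normal graphs over this interval. Their difference solves a linear equation whose coefficients converge to those of $L$. By Sturm's theorem it has a zero. ∎

Let $\ell$ be one of $\pm x,\pm y$. An *$\ell$-cap* is an embedded geodesic arc in $\{\ell>0\}$ with both ends on $\{\ell=0\}$. By Lemma 2.1 it consists of two graphs over an interval $0<\ell<T$, joined at a tip. We call $T$ its *height*, and write $D(t)$ for the distance between its two points on $\{\ell=t\}$.

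**Lemma 2.3.** *Suppose the heights $T_j$ of a sequence of $\ell$-caps tend to the upper end of the range of $\ell$ in the limit domain. Then $D_j(t_1)\to0$ for each fixed $t_1>0$ in that range.*

*Proof.* Reflect and relabel the coordinates so that $\ell=x$, and suppress $j$. Let $\Phi\in(-\pi,\pi)$ and $\Delta b>0$ be the differences of $\phi$ and of $b$ between the upper and the lower graph. By (1),
$$D'=\varkappa\Phi\quad\text{with }\varkappa\ge1,\qquad \Phi'=aD'-\Delta b .$$
At the tip $D=0$ and $\Phi=-\pi$. Integration gives
$$a(t)D(t)+\int_t^T(a'D+\Delta b)=\pi+\Phi(t)<2\pi. \tag{2}$$

As in [PW, Lemma 2.5], use the integrating factor $\mu=\exp(-\int a\varkappa)$. Then $\mu\Phi$ decreases, so $\Phi(t)\ge-\pi\mu(t_3)/\mu(t)$ for $t<t_3<T$. Multiply by $\varkappa$, integrate, and let $t_3\to T$. This gives
$$D(t_1)\le D(t)+\frac{\pi}{a(t_1)}\exp\Big(-\int_t^Ta\Big),\qquad t_1\le t<T.$$
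For fixed $t_2$ the last term tends to zero uniformly in $t\in[t_1,t_2]$.

If originally $\ell=\pm y$, the function now called $a$ is unbounded, and (2) gives $\limsup D_j(t_1)\le2\pi/a(t_2)$. If originally $\ell=\pm x$, the range of $\ell$ is unbounded and $\Delta b\ge D/2$, so (2) gives $\limsup D_j(t_1)\le4\pi/(t_2-t_1)$. In both cases let $t_2$ tend to the end of the range. ∎

**Lemma 2.4.** *Let $d$ denote the distance to a wall, at which $G$ vanishes to order $k$. For every $c\in\mathbb R$, exactly one geodesic converges to the point $x=c$ of that wall. Near the wall it is a graph $x=f(d)$ with*
$$f'(d)=-\frac{a(c)}{k+1}\,d+o(d),$$
*and $f$ depends continuously on $c$ in $C^1$. For an actual foliation, the hypersurface it generates closes up smoothly along a dilated focal leaf.*

*Proof.* By Lemma 2.1 such a geodesic is a graph near the wall. With $\tan\phi=f'$, its equation is $(G\sin\phi)'=-Ga(f)\cos\phi$. Since $G\to0$ at the wall, this is equivalent to
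$$\sin\phi=-\frac1G\int_0^dGa(f)\cos\phi,\qquad f=c+\int_0^d\tan\phi .$$
As $G$ increases with $d$, every solution has $\phi=O(d)$, and the system is a contraction on a short interval. This gives existence, uniqueness, continuity and the expansion.

The equation also bounds $f''$. So the hypersurface extends to a $C^{1,1}$ radial graph over a neighbourhood of the focal leaf in $S^n$. It solves the self-shrinker equation almost everywhere, and is smooth by elliptic regularity. ∎

## 3 Existence of closed curves

**Proposition 3.1.** *Let $(a_j,b_j)\to(a,b)$ be admissible, and let $\gamma_j$ be simple closed geodesics. Then a subsequence converges smoothly, with multiplicity one, to a simple closed geodesic of $(a,b)$.*

*Proof.* Compact sets are taken in the limit domain.

*Step 1: if $\gamma_j(s_j)$ and $\gamma_j(s_j')$ converge to the same point of the domain, then their distance along $\gamma_j$ tends to zero.*

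We may assume that the tangents converge. The limiting tangents are not transversal, because $\gamma_j$ is simple. So for one choice of sign, $\gamma_j(s_j+\cdot)$ and $\gamma_j(s_j'\pm\cdot)$ have the same limit, and they meet as in Lemma 2.2. Each point of a simple closed curve has a single parameter modulo the length, and a single oriented tangent. Hence the sign is $+$, and $s_j-s_j'\to0$ modulo the length.

Together with Lemma 2.3, Step 1 has the following consequence. If $\ell$-caps of the $\gamma_j$ meet a fixed compact subset of a line $\{\ell=t\}$ with $t>0$, then their heights stay away from the end of the range of $\ell$.

*Step 2: if $x=f(y)$ is a geodesic graph over $[y_1,y_2]$ with $y_1>0$, then*
$$|f(y_1)|\le|f(y_2)|+\frac{\pi}{2b(y_1)}. \tag{3}$$

Suppose the maximum of $f$ is positive and is attained before $y_2$. By Lemma 2.1, $f$ decreases from there until it vanishes or $y=y_2$. On that interval $\phi\in(-\frac\pi2,0]$ and $\phi'=bf'-a(f)\le b(y_1)f'$. So the total decrease of $f$ is at most $\pi/(2b(y_1))$. The same argument applies to $-f$, and also in the half $y<0$.

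*Step 3: the $\gamma_j$ stay in a compact set.*

Fix a small $y_1>0$ and any $K>0$. By (3), a point of $\gamma_j$ with $|x|\le K$ and $|y|>y_1$ lies on a $(\pm y)$-cap that meets a fixed compact subset of $\{|y|=y_1\}$. By Step 1, the sets $\gamma_j\cap\{|x|\le K\}$ therefore stay in a compact set. Taking $K=1$ and applying Step 1 to the $(\pm x)$-caps shows that $|x|$ is bounded on the $\gamma_j$. Now take $K$ to be this bound.

The curvatures and their derivatives are now bounded by $(*)$, so the lengths are bounded below. Step 1 and the pigeonhole principle bound the lengths above. A subsequence therefore converges to a closed geodesic. By Step 1 it is simple and traversed once. ∎

**Proof of Theorem A.** Join the given pair to the Gaussian pair by a path of admissible pairs, parametrised by $\lambda\in[0,1]$: first change $g$ to $2$, then send $m_1,m_2$ to infinity.

Call a counterclockwise simple closed geodesic an *oval* if it meets $x=0$ exactly twice. An oval passes exactly once, and transversally, through the section $\{x=0,\ \cos\alpha<0\}$, on which we use the coordinates $(y,\alpha)$. So it corresponds to a fixed point of the first return map $P_\lambda$, which is defined nearby.

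Let $\mathcal K$ be the set of all triples $(\lambda,y,\alpha)$ arising from ovals. By Proposition 3.1 and transversality, $\mathcal K$ is compact. It is also open in the set of fixed points, because a closed geodesic that is $C^1$-close to an oval is an oval. By homotopy invariance, the total fixed point index of the ovals of $P_\lambda$ does not depend on $\lambda$.

For the Gaussian pair, $(*)$ is the equation of self-shrinking plane curves. By Abresch and Langer [AL], its only simple closed solution is the unit circle. There $Lu=\ddot u+2u$, so $DP_1$ has eigenvalues $e^{\pm2\pi i\sqrt2}$ and
$$\det(I-DP_1)=2-2\cos(2\pi\sqrt2)>0.$$
The total index is therefore $1$. In particular the given pair has an oval, and it generates the required self-shrinker. ∎

**Proof of Proposition C.** Here $g=2$. By Proposition 3.1 and [AL], all simple closed geodesics converge to the unit circle as $\min(k,l)\to\infty$. The return maps converge in $C^1$ near the corresponding fixed point, and $I-DP_1$ is invertible. So for large $k,l$ there is exactly one fixed point nearby. ∎

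## 4 Existence of arcs between the walls

For $c\ge0$ let $\gamma_c$ be the geodesic that leaves the upper wall at $x=c$. Thus $\gamma_0$ is the round sphere.

For $c>0$ the coordinate $x$ initially decreases, by Lemma 2.4. Let $\Gamma_c$ be the maximal initial arc on which $\dot x<0$; it is a graph over the $x$-axis. Let $N(c)$ be the number of critical points of $y$ on $\Gamma_c$. These points are nondegenerate, so the sets $\{N\ge j\}$ are open.

**Lemma 4.1.**

1. *If $N(c)<\infty$, then $\Gamma_c$ ends either at a vertical tangent inside the strip or on a wall.*
2. *In the first case $N$ is constant near $c$. In the second case $N\le N(c)+1$ near $c$.*
3. *$N(c)\le1$ for all small $c>0$.*

*Proof.* (1) The coordinate $y$ is eventually monotone, so we only need to exclude $x\to-\infty$. Suppose this happens. In $d\alpha=a\,dy-b\,dx$, both $\alpha$ and $a$ are bounded and $b$ eventually has one sign. Hence $\int b\,dx$ converges. It follows that $y\to0$ and that $\alpha$ converges, necessarily to a horizontal direction. So $G|\cos\alpha|\to1$.

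On the other hand $\frac d{ds}(G\cos\alpha)=-Ga\sin^2\alpha$. So $G|\cos\alpha|\le1$ is non-increasing on $\Gamma_c\cap\{x<0\}$. This forces $\gamma_c$ to be the axis $y=0$, which it is not.

(2) The first case follows from Lemma 2.1 and continuous dependence. In the second case, let $\Gamma_c$ end at $x=x_e$, and suppose that $c_j\to c$ with $N(c_j)\ge N(c)+2$. The critical point number $N(c)+1$ of $\Gamma_{c_j}$ tends to the wall. It is the tip of a cap contained in $\Gamma_{c_j}$, because the next critical point lies on the other side of $y=0$.

At a fixed level of $y$, the incoming branch of this cap converges to a point with $x>x_e$. The outgoing branch satisfies $x\le x_e+o(1)$. This contradicts Lemma 2.3.

(3) Suppose that $c_j\to0$ with $N(c_j)\ge2$. The first critical point tends to the lower wall and is the tip of a cap in $\Gamma_{c_j}$. The incoming branch converges to the axis $x=0$. By Lemma 2.3 so does the outgoing branch. By continuous dependence, the outgoing branch then follows any given compact part of that axis before the second critical point is reached. By Lemma 2.2 the two branches meet, which is impossible on a graph. ∎

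The remaining ingredient will be proved in Section 5.

**Proposition 4.2.** *If $g=6$ and $m_1=m_2=2$, then $N(c)\ge3$ for all large $c$.*

**Proof of Theorem B.** For $j=2,3$ put $c_j=\inf\{c:N(c)\ge j\}$. By Lemma 4.1(3) and Proposition 4.2, $0<c_j<\infty$. Openness gives $N(c_j)<j$, although $c_j$ is a limit of points with $N\ge j$. By Lemma 4.1, $\Gamma_{c_j}$ ends on a wall and $N(c_j)=j-1$. By Lemma 2.4, this embedded arc generates a smooth closed embedded self-shrinker.

The arc $\Gamma_{c_3}$ starts downwards and $y$ changes direction twice, so it ends on the lower wall. Parametrise it as $(r(\sigma),\varphi(\sigma))$ for $\sigma\in[0,\pi/6]$, with $\varphi(\sigma)=\sigma$ near both ends. On each geodesic of $S^{13}$ normal to $V_1$, send the point at distance $\sigma$ from $V_1$ to $r(\sigma)$ times the point at distance $\varphi(\sigma)$. Near the focal leaves this is the radial graph map of Lemma 2.4. It is therefore a diffeomorphism from $S^{13}$ onto the self-shrinker. A round self-shrinker is centred at the origin, and here $r$ is not constant. So this self-shrinker is not round.

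The arc $\Gamma_{c_2}$ returns to the upper wall. It generates the double of the normal disc bundle of $V_2$, which is an $S^3$-bundle over $V_2$. Its reflection in $y=0$ gives the example over $V_1$. ∎

## 5 Proof of Proposition 4.2

Now $g=6$, $m_1=m_2=2$ and $n=13$. On $\Gamma_c$ put
$$z=\tfrac12r^2,\qquad t=-\log z,\qquad \delta=\tfrac{13}2-z,\qquad w=\sin2y.$$
The time $t$ increases along $\Gamma_c$, and in this section a prime denotes $d/dt$. Thus $\delta'=z$.

Define $\psi\in(-\frac\pi2,\frac\pi2)$ by $y'=\frac32\tan\psi$. Equation (1) becomes
$$\psi'=\delta\tan\psi-6\tan2y, \tag{4}$$
or equivalently
$$w''=\delta w'-18w+\varepsilon\,(\delta w'-27w),\qquad \varepsilon=\tan^2\psi=\frac{w'^2}{9(1-w^2)}. \tag{5}$$
By Lemma 2.4,
$$\delta w'-27w\to0\quad\text{at an endpoint on a wall.} \tag{6}$$

We estimate the curve at the first zero of $w$, and then carry the estimate to the third zero. Finally we show that $w$ has one more critical point. All numerical inequalities concern explicit elementary functions of one variable.

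### 5.1 The first zero

**Lemma 5.1.** *For large $c$ the function $w$ has a zero on $\Gamma_c$. At the first zero, $8.73<z<14$ and $|w'|<0.29$.*

*Proof.* Let $\zeta=1/z$ and define
$$\begin{aligned}
\bar w&=1-18\zeta+112.5\zeta^2-330\zeta^3+474\zeta^4,\\
\bar v&=-\bar w'=18\zeta-225\zeta^2+990\zeta^3-1896\zeta^4,\\
E&=\bar w''-\delta\bar w'+18\bar w=\zeta^2(22.5-579\zeta+3792\zeta^2)>0,\\
B&=\delta\bar w'-27\bar w=-9+144\zeta-585\zeta^2+579\zeta^3-474\zeta^4.
\end{aligned}$$
For $\zeta\in(0,0.115]$, the function $\bar w$ is convex and decreasing in $\zeta$, and $\bar v$ is concave. The zero $\zeta_*$ of $\bar w$ lies in $(0.1145,0.11451)$. On $(0,\zeta_*]$ we have:

- **(a)** $0<\bar v<0.46$, and $\bar v(\zeta_*)<0.2715$.
- **(b)** $B<0$ for $\zeta\le0.095$. For $\zeta\ge0.095$ we have $B<0.61$, $E>0.015$, $\bar v<0.374$ and $\bar w<0.061$.
- **(c)** $E\le0.05\,\bar w$ for $\zeta\le0.085$, and $\int_{0.085}^{\zeta_*}E\,d\zeta/\zeta<0.0085$.
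- **(d)** $324\,\bar w^2\le\frac13\delta^2(1-\bar w^2)$.

The bounds in (b) follow from monotonicity and the endpoint values. For (c), we have $E<0.0087$ and $\bar w>0.189$ on $(0,0.07]$, while $E<0.005$ and $\bar w>0.104$ on $[0.07,0.085]$.

For (d), note that
$$(1-6.5\zeta)(1-8.7\zeta)-\bar w=\zeta(2.8-55.95\zeta+330\zeta^2-474\zeta^3)>0.$$
Hence $\bar w/|\delta|\le\zeta(1-8.7\zeta)\le1/34.8$. Now use $1-\bar w^2>0.806$ for $\zeta\ge0.04$, and, by concavity, $1-\bar w^2\ge20\zeta$ for $\zeta\le0.04$.

*Position of the zero.* By Lemma 2.1 no vertical tangent occurs while $z>13/2$. Let $z_c$ be the initial value of $z$, and put $v=-w'$, $R=v/w$ and $\bar R=\bar v/\bar w$. Then
$$R'=R^2-|\delta|R+18-\varepsilon(|\delta|R-27).$$
By (6), initially $R=27/|\delta|$, and this exceeds $\bar R$ for large $c$. As long as $R\ge\bar R$, the function $w$ decreases and
$$w\le\hat w:=\lambda\bar w,\qquad\lambda=1/\bar w|_{z=z_c}=1+o(1)\quad(c\to\infty).$$

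At a first point where $R=\bar R$ we would have $(R-\bar R)'=(E-\varepsilon B)/\bar w$. By (b) this is positive, because $\varepsilon<0.016$ there if $B\ge0$. So no such point exists. Hence $w$ vanishes at some $z\ge1/\zeta_*>8.73$.

Similarly, at a point where $R=28/|\delta|$ and $z\ge14$,
$$\Big(R-\frac{28}{|\delta|}\Big)'\le\frac{784-28z}{\delta^2}-10<0.$$
So $R$ stays finite for $z\ge14$, and the zero has $z<14$.

*Slope at the zero.* We compare $v$ with $\hat v=\lambda\bar v$ at equal values of $w$ and $\hat w$. Let $\hat z\le z$ be the point at which $\hat w$ takes the value $w$. We evaluate $\hat v$ and $E$ at $\hat z$, and put $\Delta(w)=v-\hat v$. Initially $\Delta=o(1)$. We have
$$\frac{dv}{dw}=|\delta(z)|-\frac{18w}v+\frac{\varepsilon(|\delta|v-27w)}v,\qquad 
\frac{d\hat v}{dw}=|\delta(\hat z)|-\frac{18w}{\hat v}+\frac{\lambda E}{\hat v}.$$

Consider a point where $\Delta\ge0.01$. If $\hat z\ge3000$, then $|\delta|v-27w>0$. Otherwise, maximising over $v$ and using (d) gives, uniformly,
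$$\varepsilon(27w-|\delta|v)\le\frac{324w^3}{\delta^2(1-w^2)}\le\Big(\frac13+o(1)\Big)w.$$
In both cases
$$v\hat v\,\frac{d\Delta}{dw}\ge\big(18\Delta-0.154\big)w-\lambda vE. \tag{7}$$

If $\Delta=0.01$ and $1/\hat z\le0.085$, then by (a) and (c) the right-hand side exceeds $(0.026-0.024)w>0$. Since $w$ is decreasing, $\Delta$ stays below $0.01$ in this range. Afterwards, (7) gives $d\Delta/dw\ge-\lambda E/\hat v$ wherever $\Delta\ge0.01$. So at $w=0$, for large $c$,
$$v\le\lambda\bar v(\zeta_*)+0.01+\lambda\int_{0.085}^{\zeta_*}E\,\frac{d\zeta}\zeta<0.29.\qquad∎$$

### 5.2 The second and third zeros

**Lemma 5.2.** *For large $c$ the function $w$ has a third zero on $\Gamma_c$, preceded by two critical points. At this zero $z\ge2.009$ and $\varepsilon<0.15$.*

*Proof.* Put $X=w\sqrt{2-w^2}$ and $Y=(1-w^2)\sin\psi$. By (4),
$$X'=\omega Y,\qquad Y'=\delta Y-\omega X,\qquad \omega^2=\frac{36\,G}{(1+G)\cos^2\psi},$$
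where $G=1-w^2=\sqrt{1-X^2}$. Write $(X,Y)=A(\sin\vartheta,\cos\vartheta)$. Then
$$A^2=1-G^2\cos^2\psi,\qquad \vartheta'=\omega-\delta\sin\vartheta\cos\vartheta,\qquad (\log A)'=\delta\cos^2\vartheta. \tag{8}$$
As long as $A$ stays away from $1$, the curve reaches neither a wall nor a vertical tangent. Moreover
$$\omega^2>17.95\ \text{ if }|X|\le0.101,\qquad \omega^2>17.77\ \text{ if }|X|\le0.222. \tag{9}$$
At a zero of $w$ we have $A=|\sin\psi|$. So $A<0.0963$ at the first zero.

We treat the two half-turns of $\vartheta$ separately. After changing the signs of $w$ and $\psi$ if necessary, $\vartheta$ runs from $0$ to $\pi$ on each. We compare with the *model* solution $(\tilde z,\tilde A)$ of (8), in which $\omega^2$ is replaced by a constant $\mu$. The model starts at $\vartheta=0$, $\tilde z=z_0$, $\tilde A=A_0$, with the following data.

| half-turn | $\mu$ | $A_0$ | $z_0$ | $z_1$ | $h(z)$ |
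|---|---|---|---|---|---|
| first | $17.95$ | $0.0963$ | $8.73$ | $4.39$ | $1-0.07z+0.0046z^2$ |
| second | $17.77$ | $0.1003$ | $4.39$ | $2.009$ | $z^{-0.18}$ |

*Position of the next zero of the model.* Let $\varrho=z^{13/2}e^{-z}$. The function $f=\sqrt\varrho\,\tilde X$ solves
$$f''+\Omega f=0,\qquad\Omega=\Omega_0+\tfrac{15}4z-\tfrac14z^2,\qquad\Omega_0=\mu-\tfrac{169}{16}.$$
Let $T=\log(z_0/z_1)$, and measure $t$ from $z_0$. The mean of $\Omega$ on $[0,T]$ with weight $\sin^2(\pi t/T)$ is
$$\Omega_0+\frac{15(z_0-z_1)}{4T}\,\frac{4\pi^2}{4\pi^2+T^2}-\frac{z_0^2-z_1^2}{8T}\,\frac{\pi^2}{\pi^2+T^2}.$$
In the two cases this exceeds $20.90$ and $16.16$, whereas $\pi^2/T^2$ is less than $20.89$ and $16.153$. By the Rayleigh principle, the model completes its half-turn at some $\tilde z>z_1$. In the first case we also have $\tilde z<4.5$ there, because $\Omega\le21.45$.

*Amplitude of the model.* The function
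$$I=hf'^2-h'ff'+(\tfrac12h''+h\Omega)f^2$$
equals $\mu h\varrho\tilde A^2$ at the zeros of $f$. It satisfies $I'=-Q_hf^2$, where $Q_h$ is linear in $h$ and
$$Q_{z^j}=z^j\Big(\tfrac12j^3+2j\Omega_0+\tfrac{15}4(2j+1)z-\tfrac12(j+1)z^2\Big).$$
In the two cases,
$$Q_h=z\,(2.68075-1.13317z+0.15625z^2-0.0069z^3),$$
$$Q_h=z^{-0.18}(-2.597616+2.4z-0.41z^2).$$
Both are positive on $[z_1,z_0]$. The cubic has its minimum there near $z=6.05$, with value above $0.016$. The quadratic is concave and positive at both endpoints.

So $I$ decreases. Also, $h\varrho$ is increasing in $z$ on $[z_1,4.5]$. Hence the model multiplies its amplitude by at most
$$\Big(\frac{(h\varrho)(z_0)}{(h\varrho)(z_1)}\Big)^{1/2}<\begin{cases}1.0374&\text{on the first half-turn,}\\3.596&\text{on the second.}\end{cases} \tag{10}$$

On the second half-turn we also need a bound at $\vartheta=\pi/2$. There $f'=-\delta f/2$ and $h'=0.18h$, so $I\ge\mu h\varrho\tilde A^2$. Since $\vartheta'<6.47$ in the model, this point has $\tilde z>2.009\,e^{\pi/12.94}>2.56$. Therefore
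$$\tilde A(\tfrac\pi2)\le0.1003\Big(\frac{(h\varrho)(4.39)}{(h\varrho)(2.56)}\Big)^{1/2}<0.221. \tag{11}$$

*Comparison.* Suppose the actual half-turn starts with $z\ge z_0$ and $A\le A_0$, and consider it as long as $\omega^2\ge\mu$. Since $|\delta|<7.5<2\omega$, we can use $\vartheta$ as the parameter:
$$\frac{d\log z}{d\vartheta}=\frac{-1}{\omega-\delta\sin\vartheta\cos\vartheta},\qquad 
\frac{d\log A}{d\vartheta}=\frac{\delta\cos^2\vartheta}{\omega-\delta\sin\vartheta\cos\vartheta}.$$
The first equation gives $z\ge\tilde z$, that is $\delta\le\tilde\delta$, at equal $\vartheta$. The second right-hand side is an increasing function of $\delta/\omega$. So $A/\tilde A$ does not increase where $\tilde\delta\ge0$.

The case $\tilde\delta<0$ occurs only at the start of the first half-turn. There $A\le0.0963$, so $\omega^2\le18/(1-A^2)<18.19$. Since $|\tilde\delta|\le2.23$, the function $\log A$ decreases at least $0.99$ times as fast as $\log\tilde A$. The total decrease of $\log\tilde A$ is at most $\int_{6.5}^{8.73}(z-6.5)\,dz/z<0.32$. Thus $A\le e^{0.0032}\tilde A$ on the first half-turn.

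On that half-turn $\tilde A$ first decreases and then increases. So (10) gives $A<0.1003$ throughout. By (9), the condition $\omega^2\ge\mu$ persists. The second zero is therefore reached with $z\ge4.39$ and $A<0.1003$.

On the second half-turn $A\le\tilde A$, and $\tilde A$ increases. The function $|X|$ is largest at $\vartheta=\pi/2$, so (9) and (11) show that $\omega^2\ge\mu$ persists. By (10), the third zero is reached with $z\ge2.009$ and $A<0.361$. There $\varepsilon=A^2/(1-A^2)<0.15$. Each half-turn contains one critical point of $w$, at $\vartheta=\pi/2$. ∎

### 5.3 The third critical point

After the third zero we may assume that $w,w'>0$, and we put $u=w/w'$. As long as $w'>0$, equations (4) and (5) give
$$u'=1-u(\delta-18u)-\varepsilon u(\delta-27u),\qquad \varepsilon'=2\varepsilon(1+\varepsilon)(\delta-18u). \tag{12}$$

**Lemma 5.3.** *After the third zero, $\Gamma_c$ reaches a point with $w'>0$ and $\delta-27u<0$.*

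*Proof.* Define the following polynomials in $u$:
$$\bar\delta=4.491+2.05u+5u^2,\qquad \nu=0.675+5u,\qquad e_1=\bar\delta-18u,\qquad e_2=\bar\delta-27u,$$
$$U=1-u(e_1+\nu)=1-5.166u+10.95u^2-5u^3.$$
The first positive zero $u_*$ of $e_2$ is less than $0.19$. On $[0,0.19]$ we have $U>0.37$ and $e_1>0$. We claim that the following two polynomials are also positive there:
$$P_1=(2.05+10u)U-(6.5-\bar\delta),$$
$$P_2=\big(5e_2+(24.95-10u)\nu\big)U-2\nu(e_2+\nu)e_1.$$

The first is
$$P_1=0.041+1.4597u-24.2125u^2+99.25u^3-50u^4.$$
Bound the last two terms below by $89.75u^3$. The resulting cubic has its minimum on the interval near $u=0.1416$, with value above $0.01$.

The second is
$$P_2=7.9755669-209.568735u+1665.3378125u^2-3563.79375u^3+1521.25u^4-125u^5.$$
Expanding in $\sigma=u-0.085$ gives $P_2\ge0.084-0.003|\sigma|+500\sigma^2>0$.

Now consider the region
$$0\le u\le u_*,\qquad \delta\le\bar\delta(u),\qquad \varepsilon\le\frac{\nu}{e_2+\eta},$$
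where $\eta>0$ is small. By Lemma 5.2 the solution starts in this region, since $0.15<0.675/4.491$. In the region $u'\ge U$, by (12).

On the face $\delta=\bar\delta$ we have $(\bar\delta-\delta)'\ge P_1>0$. On the face $\varepsilon=\nu/(e_2+\eta)$ we have
$$\nu(e_2+\eta)\Big(\log\frac{\nu}{e_2+\eta}-\log\varepsilon\Big)'\ge P_2-O(\eta)>0.$$
So the solution cannot leave through either face. Its slope stays bounded, so $\Gamma_c$ continues until $u=u_*$. At that point $\delta-27u<e_2(u_*)=0$. ∎

**Proof of Proposition 4.2.** Continue from the point given by Lemma 5.3. While $\delta-27u<0$, equation (12) gives
$$u'\ge1-\delta u+18u^2. \tag{13}$$
The right-hand side exceeds $0.4$, and it is at least $1$ when $z\ge13/2$. Since $z<14$, it follows that $(\delta-27u)'=z-27u'<0$. So $\delta-27u$ stays negative and bounded away from zero, and $u$ increases.

Consequently $\Gamma_c$ cannot end while $w'>0$. At a vertical tangent we would have $u\to0$, and on a wall we would have $\delta-27u\to0$ by (6). By (13), $u$ becomes infinite in finite time. This gives a third critical point of $w$, and hence of $y$, on $\Gamma_c$. ∎
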